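\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pre}[2]{\medskip\noindent\textbf{#1.} {\itshape #2}\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Character Bounds for Compact $p$-adic Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

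\begin{abstract}
Let $\cO$ be the ring of integers of a non-archimedean local field and $\chi$ an irreducible character of $\SL_n(\cO)$ or $\GL_n(\cO)$, $n\ge5$. We prove that $|\chi(g)|\le\chi(1)^{1-cs/n}$, where $s$ is the codimension of the largest eigenspace of the reduction of $g$ and $c>0$ is an absolute constant. There is a corresponding bound for elements close to the center. For characters which factor through the residue field this is a theorem of Larsen and Tiep. For the others no classification is available, and our proof does not use one. As a consequence, the product of $O(n/s)$ random conjugates of $g$ has a density uniformly close to $1$, with constants independent of the rank and of the field.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a compact group and let $\chi$ be an irreducible character of $G$. The ratios $\chi(g)/\chi(1)$ are the eigenvalues of convolution by the conjugacy class of $g$, so upper bounds for them control products of classes and random walks. For finite groups of Lie type such bounds have a long history, from the work of Gluck \cite{Gl} through \cite{LST}, \cite{BLST} and \cite{GLT}. It led to a bound for all finite classical groups which is optimal up to the constant in the exponent. For $\SL_n$ it reads as follows.

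\begin{theorem}[Larsen--Tiep \cite{LT}]\label{LT}
There is an absolute constant $\sigma>0$ such that for $n\ge5$, every irreducible character $\chi$ of $\SL_n(\F_q)$ satisfies
\[
|\chi(g)|\le\chi(1)^{1-\sigma s/n},
\]
where $s$ is the codimension of the largest eigenspace of $g$.
\end{theorem}

Our subject is whether this remains true when $\F_q$ is replaced by $\Z/p^r\Z$, or more generally by the ring of integers $\cO$ of a non-archimedean local field. The proof of Theorem~\ref{LT} relies on the classification of the irreducible characters. Over $\cO$ the classification problem is wild \cite{Na}.

For a \emph{fixed} group some power savings are known. Finis and Lapid \cite{FL} and Ab\'ert et al.\ \cite{A+} bound fixed point ratios in congruence quotients, and Fr\k{a}czyk \cite{Fr} bounds irreducible characters in rank one. Bounds uniform in the rank were recently found for the compact classical Lie groups \cite{Lie}. As far as we know, no bound of the strength of Theorem~\ref{LT} has been available for $p$-adic groups of growing rank. We prove one here for the linear groups.

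Let $\p=\pi\cO$ be the maximal ideal of $\cO$ and $\F_q=\cO/\p$. Let $G$ be a closed subgroup with
\[
\SL_n(\cO)\le G\le\GL_n(\cO),\qquad n\ge5,
\]
and let $G_j$ be the kernel of reduction modulo $\p^j$, with $G_0=G$. An element of $G_j$ can lie in the kernel of characters of large degree, so a bound valid for all elements has to take $j$ into account.

\begin{definition}
(a) The \emph{depth} of a non-scalar $g\in G$ is the largest $j\ge0$ such that $g$ is scalar modulo $\p^j$. Write $g=z+\pi^jY$ with $z\in\cO$ and $Y\in M_n(\cO)$, and let $\bar Y$ be the reduction of $Y$. The \emph{support} of $g$ is
\[
\supp(g)=\min_{\lambda\in\F_q}\mathrm{rank}(\bar Y-\lambda).
\]

(b) Let $\rho$ be an irreducible representation of $G$ with character $\chi$. We denote by $D_j(\chi)$ the dimension of the linear span of $\rho(G_j)$. The \emph{level} of $\chi$ is the least $r\ge0$ such that $G_r$ acts by scalars.
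\end{definition}

Thus $D_0(\chi)=\chi(1)^2$. In general $D_j(\chi)=\sum\theta(1)^2$, where $\theta$ runs over the distinct irreducible constituents of $\chi|_{G_j}$. Our main result is:

\pre{Theorem \ref{main}}{There is an absolute constant $c>0$ such that for every irreducible character $\chi$ of $G$ and every $g\in G$ of depth $j$,
\[
\frac{|\chi(g)|}{\chi(1)}\le D_j(\chi)^{-c\,\supp(g)/n}.
\]
In particular, $|\chi(g)|\le\chi(1)^{1-2c\,\supp(g)/n}$ if $g$ is not scalar modulo $\p$.}

There is no restriction on the characteristic, the residue field or the ramification. The exponent is best possible apart from the value of $c$ (see \S8). The theorem contains Theorem~\ref{LT}, and gives a proof of it that does not use Deligne--Lusztig theory. It also yields an analogue of Gluck's bound, which decays exponentially with the level:

\pre{Corollary \ref{gluck}}{If $\chi$ has level $r$ and $g$ has depth $j<r$, then
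\[
|\chi(g)|/\chi(1)\le q^{-c\,\supp(g)(r-j)/2}.
\]}

Liebeck and Shalev \cite{LS} determined, up to a constant, how many copies of a conjugacy class are needed to cover a finite simple group. The corresponding result for mixing times is in \cite{LT}. In our setting we obtain both:

\pre{Theorem \ref{mixing}}{There is an absolute constant $C$ with the following property. Let $G=\SL_n(\cO)$, and let $g_1,\dots,g_m\in G_j$ have depth $j$ and satisfy $\sum\supp(g_i)\ge Cn$. Then the product of independent random $G$-conjugates of $g_1,\dots,g_m$ has a continuous density $\varphi$ on $G_j$, and $|\varphi-1|\le q^{-n}$ everywhere. In particular, the product of the $m$ classes is $G_j$.}

The proof of Theorem~\ref{main} goes through the restriction of $\chi$ to an abelian group of block unitriangular matrices. This restriction defines a random matrix $\beta$, and $|\chi(g)|/\chi(1)$ is bounded by a negative moment of the size of its image. Over a field, the rank of $\beta$ is the notion of rank of Howe \cite{Ho}, which Gurevich and Howe \cite{GH} applied to character ratios.

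The main point is to show that $\beta$ is rarely small. If it is small with substantial probability, then bounded generation forces the stabilizer of $[n/4]$ rows to have a large commuting algebra. On the other hand, three random conjugates of this stabilizer already give a bounded density on the group. We see this by comparing $\GL_n$ with the additive group of matrices. Over finite fields, Fourier analysis on that additive group was used to study $\SL_n$ by Evra, Kindler and Lifshitz \cite{EKL}. Bounded generation by blocks comes from Dennis and Vaserstein \cite{DV} and Kassabov \cite{Ka}.

The random matrix $\beta$ is introduced in \S2, and bounded generation is treated in \S3. In \S4 we bound character values in terms of $\beta$. The commuting algebra is estimated in \S5, and Theorem~\ref{main} is proved in \S6. Products of classes are the subject of \S7, and \S8 lists some remaining problems.

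\bigskip
\noindent\textbf{Notations and Conventions}
\medskip

Representations are continuous, unitary and finite dimensional, so they have finite image. Haar measures have total mass $1$. The fraction field of $\cO$ is $F$, and $\psi$ is a character of $F$ which is trivial on $\cO$ but not on $\p^{-1}$. Throughout,
\[
k=[n/4]\ge n/7,\qquad d=n-k,
\]
\[
I_1=\{1,\dots,k\},\quad I_2=\{k+1,\dots,2k\},\quad J_0=\{d+1,\dots,n\}.
\]
Given a representation $(\rho,V)$, we write $\tau=\tr/\dim V$ for the normalized trace on $\End(V)$.

\section{The spectrum of a block}

Let $\beta$ be a matrix with entries in $F/\cO$. By the Smith normal form, the $\cO$-modules generated by its rows and by its columns are isomorphic. We write $|\beta|$ for their order, and put
\[
\|\beta\|=|\beta|^n .
\]
Passing to a submatrix does not increase $|\beta|$. If the rows of $\beta$ are divided between submatrices $\beta'$ and $\beta''$, then $|\beta|\le|\beta'|\,|\beta''|$.

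\begin{lemma}\label{count}
We have $\sum_{\beta\in M_n(F/\cO)}|\beta|^{-(2n+1)}<4$. Hence for $T\ge1$, at most $4T^3$ matrices of any given shape, with at most $n$ rows and $n$ columns, satisfy $\|\beta\|\le T$.
\end{lemma}

\begin{proof}
A map $\cO^n\to(F/\cO)^n$ with image isomorphic to $M$ factors through $M$, so there are at most $|M|^{2n}$ such maps. Modules of order $q^\ell$ correspond to partitions of $\ell$. The sum is therefore at most $\prod_{i\ge1}(1-q^{-i})^{-1}<4$. The second assertion follows, as $(2n+1)/n\le3$.
\end{proof}

For disjoint sets $I,J\subset\{1,\dots,n\}$, regard $M_{I\times J}(\cO)$ as a subset of $M_n(\cO)$. For $j\ge0$ let
\[
B^j_{I,J}=\{1+\pi^jX\mid X\in M_{I\times J}(\cO)\}.
\]
This is an abelian subgroup of $\SL_n(\cO)_j$. We identify its character group with $M_{I\times J}(F/\cO)$, the matrix $b$ corresponding to
\[
1+\pi^jX\mapsto\psi\Bigl(\sum b_{il}X_{il}\Bigr).
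\]

\begin{definition}
Let $\rho$ be a representation of $G$, and let $P_b$ be the projection onto the $b$-eigenspace of $B^j_{I,J}$. The \emph{spectrum} of $B^j_{I,J}$ in $\rho$ is the random matrix $\beta^j_{I,J}$ which takes the value $b$ with probability $\tau(P_b)$. We abbreviate $\beta^j_{I_1,I_2}$ to $\beta^j$.
\end{definition}

The spectrum of a smaller block is the corresponding submatrix, and $\beta^j_{I,J}$ has the same law as $\pi^j\beta^0_{I,J}$. Each $P_b$ lies in the span of $\rho(G_j)$. So for an irreducible $\rho$ with character $\chi$,
\begin{equation}\label{values}
\beta^j_{I,J}\text{ takes at most $D_j(\chi)$ values.}
\end{equation}

\begin{lemma}\label{invariance}
The law of $|\beta^j_{I,J}|$ does not change when $\rho$ is replaced by a $\GL_n(\cO)$-conjugate. It depends on $I$ and $J$ only through their cardinalities.
\end{lemma}

\begin{proof}
Every element of $\GL_n(\cO)$ is the product of an element of $\SL_n(\cO)$ and a diagonal matrix. The former preserves the isomorphism class of $\rho$. The latter normalizes $B^j_{I,J}$ and preserves $|b|$. For the second assertion, conjugate by a permutation matrix.
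\end{proof}

\begin{lemma}\label{spread}
Let $I=I'\sqcup I''$ and $J'\subset J$. For every matrix $b$, the submatrices of $\beta^j_{I,J}$ satisfy
\[
\PP\bigl(\beta^j_{I',J'}=b\bigm|\beta^j_{I'',J}\bigr)\le|\beta^j_{I'',J'}|^{-|I'|}.
\]
More precisely, the conditional law of $\beta^j_{I',J'}$ is invariant under translation by the group
\[
\{Z\beta^j_{I'',J'}\mid Z\in M_{I'\times I''}(\cO)\}.
\]
The same holds with rows and columns interchanged.
\end{lemma}

\begin{proof}
The group $B^0_{I'',I'}\le G$ normalizes $B^j_{I,J}$. It acts on characters by adding arbitrary combinations of the rows in $I''$ to the rows in $I'$. This action preserves the law of $\beta^j_{I,J}$, which gives the invariance. The group of translations has order $|\beta^j_{I'',J'}|^{|I'|}$.
\end{proof}

\section{Bounded generation}

For $j=0$ the next result is essentially contained in \cite{DV} and \cite{Ka}. We give a proof, since we need it for every $j$ and with a fixed sequence of subgroups.

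\begin{proposition}\label{bg}
There is an absolute constant $L$ with the following property. If $2k\le m\le7k$ and $j\ge0$, then
\[
\SL_m(\cO)_j=B_1B_2\cdots B_L
\]
for some $\GL_m(\cO)$-conjugates $B_1,\dots,B_L$ of $B^j_{I_1,I_2}$.
\end{proposition}

\begin{proof}
Divide $\{1,\dots,m\}$ into at most seven intervals $I_1,I_2,\dots$ of length at most $k$. Each $B^j_{I_u,I_v}$ with $u\ne v$ lies in a conjugate of $B^j_{I_1,I_2}$. It suffices to find a bounded list of subgroups, each lying in such a conjugate, such that every element of $\SL_m(\cO)_j$ is a product of boundedly many of their elements. We then repeat the list.

Suppose first that $j=0$. Our list consists of the groups $B^0_{I_u,I_v}$. As $\cO$ has stable rank one, every element of $\SL_m(\cO)$ is a product of four unitriangular matrices \cite[Theorem 1]{VSS}. A unitriangular matrix is a product of at most $21$ elements of the groups in the list and a block diagonal unitriangular matrix. We treat its diagonal blocks one at a time, pairing a block of size $e\le k$ with $e$ other indices taken from $I_1$ or from $I_2$. Up to transposition, it remains to write $\diag(u,1)\in\GL_{2e}(\cO)$, with $u$ upper unitriangular, as a bounded product of matrices
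\[
\begin{pmatrix}1&*\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\ *&1\end{pmatrix}.
\]

Write $u=(1+X_1)(1+X_2)v$, where $X_1$ and $X_2$ consist of the superdiagonal entries of $u$ in the odd and even rows respectively. Then $v$ has zero superdiagonal. There are diagonal idempotents $E_i$ with $E_iX_i=X_i$ and $X_iE_i=0$, and $\diag(1+X_i,1)$ is the commutator of
\[
\begin{pmatrix}1&E_i\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\X_i&1\end{pmatrix}.
\]
Let $N$ be the nilpotent Jordan block. The last basis vector is cyclic for the unipotent matrix $v(1+N)$, which is therefore conjugate to $1+N$. So $v$ is a commutator $xyx^{-1}y^{-1}$ in $\GL_e(\cO)$, and
\[
\diag(v,1)=\diag(x,x^{-1})\,\diag(y,y^{-1})\,\diag((yx)^{-1},yx).
\]
By Whitehead's lemma each of these three factors is a product of six matrices of the required form.

Now let $j\ge1$. Take the groups $B^j_{I_u,I_v}$ together with the conjugates of $B^j_{I_1,I_u}$, $u\ge2$, by $1+Z$, where $Z=(1\ \,0)\in M_{I_u\times I_1}(\cO)$. For $u=2$ use also $Z=N$ and $Z=N^t$. Each of these groups has the form $1+\pi^j\Lambda$ for a module $\Lambda$ of matrices of trace zero. We claim that the modules $\Lambda$ span $\mathfrak{sl}_m(\F_q)$ modulo $\p$.

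Up to off-diagonal blocks, the conjugate of $X\in M_{I_1\times I_u}(\cO)$ by $1+Z$ has $-XZ$ in the block $I_1$ and $ZX$ in the block $I_u$. The first choice of $Z$ thus reduces any matrix of trace zero to one supported in the block $I_1$. The other two then give all the matrices $[N,X]$ and $[N^t,X]$ in that block. These span $\mathfrak{sl}_k(\F_q)$, because their orthogonal complement for the trace form is the common centralizer of $N$ and $N^t$, which consists of scalars. This proves the claim.

For $i\ge j$, the quotient $\SL_m(\cO)_i/\SL_m(\cO)_{i+1}\cong\mathfrak{sl}_m(\F_q)$ is central in $\SL_m(\cO)_j/\SL_m(\cO)_{i+1}$. By the claim and induction on $i$, the product of our groups, each taken once, maps onto $\SL_m(\cO)_j/\SL_m(\cO)_i$ for every $i$. Being compact, it is the whole group.
\end{proof}

From now on $L$ is this constant.

\begin{corollary}\label{level}
Let $\chi$ be an irreducible character of $G$ of level $r>j$. Then
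\begin{enumerate}
\item[(a)] $D_j(\chi)\ge\frac12q^{(n-1)(r-j)}\ge q^{n(r-j)/2}$;
\item[(b)] $\PP(\beta^j\ne0)\ge1/(4L^2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $[G,G_i]\subset\SL_n(\cO)_i$. By Schur's lemma, $\SL_n(\cO)_i$ therefore acts non-trivially for $i<r$. Being normal, it has no non-zero fixed vector.

(a) Take $i=r-1$. By Proposition~\ref{bg} and Lemma~\ref{invariance}, the group $B^{r-1}_{\{1\},\{2\}}$ acts non-trivially. So $\beta^j_{\{1\},\{2,\dots,n\}}$ takes a value whose annihilator is $\p^e$ with $e\ge r-j$. Conjugating by $\SL_{n-1}(\cO)$, we see that it takes all $q^{(n-1)e}(1-q^{1-n})$ such values. Now use \eqref{values} and $n\ge5$.

(b) Let $\eta=\PP(\beta^j\ne0)$, and give $\End(V)$ the norm $\tau(X^*X)^{1/2}$. If $h$ lies in a conjugate of $B^j_{I_1,I_2}$, then $\rho(h)$ is within $2\sqrt\eta$ of $1$. By Proposition~\ref{bg}, $\rho(h)$ is within $2L\sqrt\eta$ of $1$ for every $h\in\SL_n(\cO)_j$. The average of these operators is $0$, so $2L\sqrt\eta\ge1$.
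\end{proof}

\section{From character values to blocks}

\begin{proposition}\label{reduction}
Let $\chi$ be a character of $G$, and let $g\in G$ have depth $j$. Then
\[
\frac{|\chi(g)|}{\chi(1)}\le\bigl(\EE\,\|\beta^j\|^{-1}\bigr)^{\supp(g)/(7n)}.
\]
\end{proposition}

\begin{proof}
Write $g=z+\pi^jY$. Choose $u_1,\dots,u_t\in\F_q^n$, with $t$ maximal, such that the $2t$ vectors $u_i,\bar Yu_i$ are independent. Let $U$ be their span. By maximality, $\bar Yu\in U+\F_qu$ for every $u\notin U$. Hence on a complement of $U$ the map $\bar Y$ is congruent modulo $U$ to a scalar $\lambda$. The image of $\bar Y-\lambda$ then lies in $U+\bar YU$, so $\supp(g)\le3t$. Thus
\[
a:=\min(t,k)\ge\supp(g)/7 .
\]

Lift $u_1,\dots,u_a$ to $e_1,\dots,e_a\in\cO^n$, and put $e_{k+i}=Ye_i$ for $1\le i\le a$. Choose $e_{a+1},\dots,e_k$ so that $e_1,\dots,e_{k+a}$ are independent modulo $\p$, and let $W$ be their span. The module $(W+YW)/W$ is generated by $k$ elements, so it lies in a direct summand of $\cO^n/W$ of rank $k$. As $2k+a\le d$, we can complete our vectors to a basis such that
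\begin{equation}\label{basis}
W+YW\subset\cO e_1+\dots+\cO e_d .
\end{equation}
By Lemma~\ref{invariance} we may assume that this is the standard basis.

Let $I=\{1,\dots,k+a\}$ and let $J$ be its complement. Then $A=B^0_{I,J}$ consists of the matrices $1+X$ with $X\cO^n\subset W$ and $XW=0$. With $P_b$ the eigenprojections of $A$, we have
\[
\frac{\chi(g)}{\chi(1)}=\sum_b\tau(P_b\rho(g)P_b),\qquad|\tau(P_b\rho(g)P_b)|\le\tau(P_b).
\]
So it is enough to bound the probability that $\beta^0_{I,J}$ takes a value $b$ with $P_b\rho(g)P_b\ne0$. Such a character $b$ has the same value at $h$ and at $g^{-1}hg$ whenever both lie in $A$.

Let $e_l^*$ be the dual basis. For $i\le a$, $l\in J_0$ and $x\in\cO$, take
\[
h=1+x\,(ge_i)\otimes e_l^*,\qquad g^{-1}hg=1+x\,e_i\otimes(e_l^*\circ g).
\]
Both lie in $A$, since $ge_i=ze_i+\pi^je_{k+i}\in W$ and $e_l^*$ vanishes on $W+gW$ by \eqref{basis}. As $x$ is arbitrary, we get
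\[
\pi^jb_{k+i,l}=-zb_{il}+\sum_{v\in J}g_{lv}b_{iv}.
\]
Thus the submatrix of $\pi^jb$ with rows $I\setminus I_1$ and columns $J_0$ is determined by the rows of $b$ in $I_1$.

Condition on the rows in $I_1$. By Lemma~\ref{spread}, the law of this submatrix is then invariant under a group of translations of order $|\pi^jb_{I_1,J_0}|^a$. Using Lemma~\ref{invariance} and Jensen's inequality, we conclude that
\[
\frac{|\chi(g)|}{\chi(1)}\le\EE\,|\beta^j_{I_1,J_0}|^{-a}=\EE\,\|\beta^j\|^{-a/n}\le\bigl(\EE\,\|\beta^j\|^{-1}\bigr)^{a/n}.\qedhere
\]
\end{proof}

\section{The stabilizer of $k$ rows}

In this section $G=\GL_n(\cO)$. Fix $j\ge0$ and an irreducible representation $(\rho,V)$ of $G$ with character $\chi$, and write $D=D_j(\chi)$. Let $f=|\chi|^2/\chi(1)^2$. For a closed subgroup $X$ of $G$, the average of $f$ over $X$ is
\[
f(X)=\frac{\dim\End_X(V)}{\chi(1)^2}.
\]
By Clifford's theorem, $f(G_j)=1/D$.

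Let $H$ be the subgroup of $G_j$ consisting of the matrices whose last $k$ rows are those of the identity, and let $S=H\cap\SL_n(\cO)$.

\begin{proposition}\label{three}
$f(H)^3\le4^7/D$.
\end{proposition}

\begin{proof}
Choose $r>j$ such that $\rho$ is trivial on $G_r$, and work modulo $\p^r$. Put $K=G_j/G_r$ and $\mathfrak M=M_n(\p^j/\p^r)$, so that $K\subset1+\mathfrak M$. Let $\nu$ be the law on $K$ of $x^{-1}hx$, where $x\in G$ and $h\in H$ are independent and uniform. We first show that
\begin{equation}\label{density}
(\nu*\nu*\nu)(g)\le4^7/|K|\qquad(g\in K).
\end{equation}

A step of the random walk defined by $\nu$ can be described as follows. From $g$, choose $x\in G$ at random. Then move to a uniform element $g'\in K$ such that the last $k$ rows of $x(g'-g)$ vanish.

Consider the walk on $1+\mathfrak M$ given by the same rule, without the requirement that $g'$ be invertible. For given $g\in K$ and $x$, the proportion of the choices for $g'$ which lie in $K$ is $1$ if $j>0$. It is $|\GL_d(\F_q)|/q^{d^2}>1/4$ if $j=0$. Each transition probability of the first walk is therefore at most $4$ times that of the second.

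The second walk adds to $g$ a uniform element of $x^{-1}\mathfrak M_0$, where $\mathfrak M_0\subset\mathfrak M$ consists of the matrices whose last $k$ rows vanish. As in \S2, the characters of $\mathfrak M$ are given by matrices $b\in M_n(F/\cO)$. The Fourier coefficient of one step at $b$ is the probability that $u^tb=0$ for each of the first $d$ columns $u$ of $x^{-1}$. Haar measure on $G$ is at most $4$ times Haar measure on $M_n(\cO)$, so this probability is at most $4|b|^{-d}$. By Fourier inversion,
\[
(\nu*\nu*\nu)(g)\le\frac{4^3}{|\mathfrak M|}\sum_b\bigl(4|b|^{-d}\bigr)^3 .
\]
Since $3d\ge9n/4\ge2n+1$, Lemma~\ref{count} gives \eqref{density}.

The operator $(\rho\otimes\bar\rho)(\nu)$ is an average of orthogonal projections, so it is positive semidefinite. Its normalized trace is $f(H)$. By convexity, $f(H)^3$ is at most the normalized trace of its cube. As $f\ge0$, it follows that
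\[
f(H)^3\le\sum_{g\in K}(\nu*\nu*\nu)(g)f(g)\le4^7f(G_j).\qedhere
\]
\end{proof}

\begin{corollary}\label{commutant}
$f(S)\le32\,D^{-1/12}$.
\end{corollary}

\begin{proof}
Let $r$ be the level of $\chi$. If $r\le j$ then $D=1$, and the bound holds because $f\le1$. Let $r>j$. The function $f$ is non-negative and constant on the cosets of $G_r$. Taking determinants shows that $S(H\cap G_r)$ has index at most $q^{r-j}$ in $H$. Hence $f(S)\le q^{r-j}f(H)$. By Corollary~\ref{level}(a), $q^{r-j}\le(2D)^{1/4}$, and the result follows from Proposition~\ref{three}.
\end{proof}

\section{The character bound}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $n\ge5$, and let $G$ be a closed subgroup with $\SL_n(\cO)\le G\le\GL_n(\cO)$. Then for every irreducible character $\chi$ of $G$ and every $g\in G$ of depth $j$,
\[
\frac{|\chi(g)|}{\chi(1)}\le D_j(\chi)^{-c\,\supp(g)/n}.
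\]
\end{theorem}

The missing ingredient is an estimate for the lower tail of $\|\beta^j\|$.

\begin{proposition}\label{tail}
Let $\epsilon=1/(48000L)$. In the setting of \S5, for every $T\ge1$,
\[
\PP(\|\beta^j\|\le T)\le16LT\,D^{-\epsilon}.
\]
\end{proposition}

\begin{proof}
We omit the superscript $j$. Call the probability $\delta$. We may assume $\delta>0$, and we put $M=8LT/\delta\ge8L$. We shall prove
\begin{equation}\label{lower}
f(S)\ge M^{-4000L}.
\end{equation}
Together with Corollary~\ref{commutant} this gives $M\ge D^\epsilon/2$, which is the assertion.

Let $I=\{1,\dots,d\}$ and $A=B_{I,J_0}$, so that $S=A\cdot\SL_d(\cO)_j$. Let $\Pi$ be the sum of the eigenprojections $P_b$ of $A$ with $\|b\|\le M^{29}$. It commutes with $\rho(A)$ and with $\rho(\GL_d(\cO))$, so $V'=\Pi V$ is a representation of $S$.

\medskip
\noindent\textbf{Claim 1.} $\tau(\Pi)\ge1/M$.
\medskip

Divide $\beta_{I,J_0}$ into $\beta'=\beta_{I_1,J_0}$ and $\beta''=\beta_{I\setminus I_1,J_0}$. By Lemma~\ref{invariance}, $\|\beta'\|\le T$ with probability $\delta$. If $\|\beta''\|>M^{28}$ then $|\beta''|^k>M^4$. So Lemmas \ref{count} and \ref{spread} give
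\[
\PP\bigl(\|\beta'\|\le T,\ \|\beta''\|>M^{28}\bigr)\le4T^3M^{-4}\le\delta/2 .
\]
Hence with probability at least $\delta/2\ge1/M$ we have $\|\beta_{I,J_0}\|\le TM^{28}\le M^{29}$. This proves Claim 1.

\medskip
Give $\End(V')$ the inner product $\langle X,X'\rangle=\tr(X'^*X)/\dim V'$. Norms of operators will refer to it. Let $Q$ be the sum of the eigenprojections $P_b$ of $B_{I_1,I_2}$ with $\|b\|>M^{637}$. Since $B_{I_1,I_2}\le\GL_d(\cO)$, the projection $Q$ commutes with $\Pi$.

\medskip
\noindent\textbf{Claim 2.} The restriction of $Q$ to $V'$ has norm at most $1/(2L)$.
\medskip

Let $\Pi'\ge\Pi$ be the sum of the eigenprojections $P_b$ of $B_{I_1,J_0}$ with $\|b\|\le M^{29}$. Both $\Pi'$ and $Q$ are sums of eigenprojections of $B_{I_1,I_2\cup J_0}$. By Lemma~\ref{count} and the column form of Lemma~\ref{spread},
\begin{align*}
\tau(\Pi Q)\le\tau(\Pi'Q)&=\PP\bigl(\|\beta_{I_1,J_0}\|\le M^{29},\ \|\beta_{I_1,I_2}\|>M^{637}\bigr)\\
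&\le4M^{87}M^{-91}.
\end{align*}
By Claim 1, $\tau(\Pi Q)/\tau(\Pi)\le4M^{-3}\le1/(4L^2)$. This proves Claim 2.

\medskip
By Proposition~\ref{bg}, $S=AB_1\cdots B_L$, where $B_i=x_iB_{I_1,I_2}x_i^{-1}$ and $x_i\in\GL_d(\cO)$. Put $Q_i=\rho(x_i)Q\rho(x_i)^{-1}$. Claim 2 holds for each $Q_i$, as $\rho(x_i)$ preserves $V'$.

For $h=h_0h_1\cdots h_L$, with $h_0\in A$ and $h_i\in B_i$, let $v_h\in\End(V')$ be the restriction of $\rho(h)$. It is a unit vector. Multiplication on either side by a unitary operator or an orthogonal projection does not increase norms. Changing one factor at a time, we find that $v_h$ is within distance $1/2$ of the restriction to $V'$ of
\begin{equation}\label{approx}
\rho(h_0)\cdot\rho(h_1)(1-Q_1)\cdots\rho(h_L)(1-Q_L).
\end{equation}
On $V'$, each of these $L+1$ factors is a linear combination of a fixed set of eigenprojections. By Lemma~\ref{count}, each such set has at most $4M^{1911}$ elements. So all the operators \eqref{approx} lie in a single subspace $\mathcal E\subset\End(V')$ with
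\[
\dim\mathcal E\le M^{1912(L+1)}.
\]

Let $\Theta$ be the average over $h\in S$ of the orthogonal projection of $\End(V')$ onto the line through $v_h$. Let $P_{\mathcal E}$ be the projection onto $\mathcal E$. We have just shown that $\tr(\Theta P_{\mathcal E})\ge3/4$. By the Cauchy--Schwarz inequality, $\tr\,\Theta^2\ge1/(2\dim\mathcal E)$. On the other hand,
\[
\tr\,\Theta^2=\int_S\int_S|\langle v_h,v_{h'}\rangle|^2\,dh\,dh'=\frac{\dim\End_S(V')}{(\dim V')^2}.
\]
As $\End_S(V')$ embeds in $\End_S(V)$, we obtain
\[
f(S)\ge\frac{\tau(\Pi)^2}{2\dim\mathcal E}\ge M^{-4000L},
\]
which is \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{reduction}, it suffices to find an absolute constant $c_1>0$ such that
\begin{equation}\label{moment}
\EE\,\|\beta^j\|^{-1}\le D_j(\chi)^{-c_1}.
\end{equation}
We may then take $c=c_1/7$.

First let $G=\GL_n(\cO)$. We may assume that $D=D_j(\chi)>1$, so that the level exceeds $j$. Proposition~\ref{tail} with $T=D^{\epsilon/2}$ gives
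\[
\EE\,\|\beta^j\|^{-1}\le16LTD^{-\epsilon}+T^{-1}\le17L\,D^{-\epsilon/2},
\]
and Corollary~\ref{level}(b) gives
\[
\EE\,\|\beta^j\|^{-1}\le1-1/(8L^2).
\]
Choose $0<\alpha<1$, depending only on $L$, such that $(17L)^\alpha(1-1/(8L^2))^{1-\alpha}\le1$. The weighted geometric mean of the two bounds is then \eqref{moment} with $c_1=\alpha\epsilon/2$.

For general $G$, choose an irreducible character $\tilde\chi$ of $\GL_n(\cO)$ lying over $\chi$. Its restriction to the normal subgroup $G$ is a sum of conjugates of $\chi$. By Lemma~\ref{invariance}, $\|\beta^j\|$ has the same law for $\chi$ and for $\tilde\chi$. Since $D_j(\tilde\chi)\ge D_j(\chi)$, the inequality \eqref{moment} for $\tilde\chi$ implies it for $\chi$.
\end{proof}

Combining the theorem with Corollary~\ref{level}(a), we get:

\begin{corollary}\label{gluck}
If $\chi$ has level $r$ and $g$ has depth $j<r$, then
\[
|\chi(g)|/\chi(1)\le q^{-c\,\supp(g)(r-j)/2}.
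\]
\end{corollary}

\section{Applications to conjugacy classes}

In this section $G=\SL_n(\cO)$.

\begin{theorem}\label{mixing}
There is an absolute constant $C$ with the following property. Let $g_1,\dots,g_m\in G_j$ have depth $j$ and satisfy $\sum\supp(g_i)\ge Cn$. Then the product of independent random $G$-conjugates of $g_1,\dots,g_m$ has a continuous density $\varphi$ with respect to Haar measure on $G_j$, and $|\varphi-1|\le q^{-n}$ everywhere.
\end{theorem}

To sum over the characters we need to count them. In characteristic zero, Aizenbud and Avni \cite{AA} bounded the degree of representation growth of $G$ independently of $n$. We need a crude bound in which the multiplicative constant is uniform as well. For a $G$-orbit $\Omega$ of irreducible characters of $G_j$, put $D_\Omega=\sum_{\theta\in\Omega}\theta(1)^2$. This equals $D_j(\chi)$ for every irreducible $\chi$ lying over $\Omega$.

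\begin{lemma}\label{growth}
For $N\ge2$ we have $\sum_{D_\Omega\le N}D_\Omega\le N^{23L}$. Every non-trivial orbit satisfies $D_\Omega\ge q^{n/2}$.
\end{lemma}

\begin{proof}
Let $\chi$ lie over $\Omega$, and let $b$ be a value of $\beta^j$. By Lemma~\ref{spread}, $b$ extends to at least $|b|^k$ values of $\beta^j_{I_1\cup J_0,I_2}$. So \eqref{values} gives $\|b\|\le D_\Omega^7$. By Lemma~\ref{invariance} the same bound holds for each conjugate of $B^j_{I_1,I_2}$.

Take finitely many orbits with $D_\Omega\le N$. Choose an irreducible representation of $G$ over each, and let $\rho$ be their direct sum. The span of $\rho(G_j)$ has dimension $\sum D_\Omega$. Write $G_j=B_1\cdots B_L$ as in Proposition~\ref{bg}. By Lemma~\ref{count}, the span of each $\rho(B_i)$ has dimension at most $4N^{21}\le N^{23}$. The first assertion follows.

If $D_\Omega=1$, then every value $b$ is $0$, so all the $B_i$ act trivially and $\Omega$ is trivial. Thus a character over a non-trivial orbit has level greater than $j$, and Corollary~\ref{level}(a) applies.
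\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixing}]
Take $C=(23L+4)/c$, and let $\mu$ be the law of the product. In an irreducible representation of $G$ with character $\chi$ lying over $\Omega$, the measure $\mu$ acts by the scalar $\prod_i\chi(g_i)/\chi(1)$. It therefore acts by this scalar in every $\theta\in\Omega$. By Theorem~\ref{main}, the scalar has absolute value at most $D_\Omega^{-23L-4}$.

So the suprema of the non-constant terms in the Fourier series of $\mu$ on $G_j$ have sum at most
\[
\sum_{\Omega\text{ non-trivial}}D_\Omega\cdot D_\Omega^{-23L-4}\le\sum_{N\ge q^{n/2}}N^{-4}\le q^{-n}.
\]
The series thus converges uniformly, and its sum $\varphi$ has the stated properties.
\end{proof}

The product of the classes is compact and contains the support of $\mu$, so it equals $G_j$. The errors $q^{-n}$ are also summable over the primes, which gives a result for arbitrary moduli.

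\begin{corollary}
Let $n\ge5$ and $g\in\SL_n(\Z/N\Z)$. Suppose that for each prime $p\mid N$, the reduction of $g$ modulo $p$ is non-scalar and has support at least $s$. If $m\ge Cn/s$, then the product of $m$ independent random conjugates of $g$ takes each value with probability between $0.9$ and $1.1$ times $|\SL_n(\Z/N\Z)|^{-1}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{mixing} with $j=0$ to a lift of each $p$-component of $g$, and use $\sum_pp^{-5}<0.04$.
\end{proof}

\section{Remarks and further problems}

The exponent in Theorem~\ref{main} has the correct order of magnitude. Let $\chi+1$ be the permutation character on the lines in $\F_q^n$. Let $g$ have unipotent reduction with support $s$, where $1\le s\le n-2$. Then
\[
\frac{\chi(g)}{\chi(1)}=\frac{q^{n-s-1}-1}{q^{n-1}-1}\ge\tfrac12\,\chi(1)^{-s/(n-1)},
\]
so $c\le1/2$. Our constant is effective but much smaller. Can one come close to $1/2$ if a multiplicative constant is allowed?

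The number of factors in Theorem~\ref{mixing} is also of the correct order. If $j=0$ and $\sum\supp(g_i)<n$, then the reduction of every element in the product of the classes has an eigenvalue in $\F_q$, so this product is not $G$.

Some restriction on $n$ is necessary. The group $\GL_2(\F_3)$ has an irreducible character of degree $2$ whose kernel is not central. We expect Theorem~\ref{main} to hold for $n=3$ and $n=4$, but we have not proved it.

We have also not treated the symplectic, orthogonal and unitary groups. They contain large abelian blocks, and the arguments of \S\S2--4 should have analogues for them. Proposition~\ref{three}, however, uses the fact that $\GL_n(\cO)$ occupies a positive proportion of an additive group. The corresponding question for the other classical groups is this: does the product of boundedly many random conjugates of the stabilizer of $[\delta n]$ vectors, for a small fixed $\delta>0$, have a density bounded by an absolute constant?

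\end{document}
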